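# Numerical homogenization without logarithms, and a log log obstruction in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every bounded, symmetric, uniformly elliptic coefficient we construct a Galerkin space with energy error $O(H)$, dimension $O(H^{-d})$, basis functions supported on single nodal patches, and $O(H^{-d})$ nonzero stiffness entries. Earlier constructions lose a power of $\log(1/H)$ in the dimension or in the supports. We also determine how many basis functions are needed at the worst node. The answer is $O(1)$ for $d=2$. For $d\ge3$ and large enough contrast it is $\Theta(\log\log(1/H))$.

## 1. The problem and the results

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain. Let $A$ be measurable and symmetric, with $I\le A\le\Lambda I$. For $f\in L^2(\Omega)$, let $u_f\in H^1_0(\Omega)$ solve $-\operatorname{div}(A\nabla u_f)=f$. For a subspace $V\subset H_0^1(\Omega)$ put
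$$\mathcal E(V)=\sup_{f\ne0}\ \inf_{v\in V}\frac{\|\nabla(u_f-v)\|_{L^2}}{\|f\|_{L^2}}.$$
Up to a factor $\sqrt\Lambda$, this is the worst-case energy error of the Galerkin method in $V$. By the min–max principle and Weyl's law, $\mathcal E(V)\lesssim H$ forces $\dim V\gtrsim H^{-d}$.

For $H^2$-regular problems, linear finite elements attain this bound with supports of diameter $O(H)$. Whether some coefficient-adapted space does the same for rough $A$ is a basic question of numerical homogenization.

### Previous results

With $\ell=\log(1/H)$, the known costs of reaching $\mathcal E(V)\lesssim H$ are as follows.

| Construction | Dimension | Support diameter | Stiffness entries |
|---|---|---|---|
| LOD [MP] | $H^{-d}$ | $H\ell$ | $H^{-d}\ell^{d}$ |
| AL basis [GGS]; compare [BL] | $H^{-d}\ell^{d+1}$ | $H$ | $H^{-d}\ell^{2d+2}$ |
| MS-GFEM [Ma] | $H^{-d}\ell^{d}$ | $H$ | $H^{-d}\ell^{2d}$ |
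| MS-GFEM with sharp widths [HMP] | $H^{-d}\ell^{d-1}$ | $H$ | $H^{-d}\ell^{2d-2}$ |
| SLOD [HP, HMP], conditional | $H^{-d}$ | $H\ell^{(d-1)/d}$ | $H^{-d}\ell^{d-1}$ |
| **Theorem 1** | $H^{-d}$ | $H$ | $H^{-d}$ |

The sharp local width bound $\exp(-cn^{1/(d-1)})$ was proved in 2026 by Jin (as credited in [HMP]) and by Hauck, Ma and Peterseim [HMP]. The SLOD row requires a basis stability assumption, and its decay rate is proved for interior patches.

Ye [Ye] proved that no deterministic construction converges uniformly if three quantities are all bounded: the support radius in layers, the number of functions per element, and the number of layers on which the coefficient is inspected. He leaves open the **support-only problem**. There the first two bounds are kept, but the basis may depend on the whole coefficient.

### New results

Let $0<H\le1/16$. For $z\in H\mathbb Z^d$ put $\omega_z=z+(-H,H)^d$. We call $z$ a *node* if $\omega_z$ meets $\Omega$. A *nodal space* is a sum over the nodes
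$$V=\sum_zV_z,\qquad V_z\subset H^1_0(\Omega\cap\omega_z),\qquad n_z=\dim V_z .$$

**Theorem 1.** Fix $\varepsilon\in(0,1]$. There are $C,c>0$, depending only on $\Omega,\Lambda,\varepsilon$, with the following property. For every $A$ and $H$ there is a nodal space with $\mathcal E(V)\le CH$ and

- (a) $\sum_z e^{cn_z}\le CH^{-d}$;
- (b) $\max_z n_z\le C\log\log(1/H)$;
- (c) $\max_z n_z\le C$ if $d=2$.

Each $V_z$ depends on $A$ only within distance $CH^{1-\varepsilon}$ of $z$.

By (a), $\dim V\le CH^{-d}$. A basis of $V$ selected from bases of the $V_z$ has at most $3^d\sum_z n_z^2\le CH^{-d}$ nonzero stiffness entries.

**Theorem 2.** Let $d\ge3$.

(i) There are an absolute constant $\Lambda_0$, a scalar coefficient $A=\kappa I$ with $1\le\kappa\le\Lambda_0$, and $c,H_0>0$ with the following property. Let $H\le H_0$, $n\ge1$ and $4^{n+1}\le\log(1/H)$. Let $V\subset H_0^1(\Omega)$ be any subspace whose restriction to each axis-parallel cube of side $2H$ has dimension at most $n$. Then
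$$\mathcal E(V)\ge c\,H^{\,1-4^{-n}/8}.$$

(ii) For every $A$, $H$ and $n\ge1$ there is a nodal space with $\max_z n_z\le n$ and
$$\mathcal E(V)\le C\,H^{\,1-Ce^{-cn}},$$
where $C,c>0$ depend only on $\Omega,\Lambda$.

For the coefficient in (i), an error bound $O(H)$ forces $n\ge\log_4\log(1/H)-O(1)$. A nodal space satisfies the hypothesis on $V$ with $n=4^d\max_z n_z$. Hence Theorem 1(b) is sharp.

Bounded support radius and bounded multiplicity on any quasi-uniform mesh also give bounded $n$. So the support-only problem has a **positive answer for $d=2$** at every contrast, and a **negative answer for $d\ge3$** at contrast at least $\Lambda_0$. In every dimension the answer is positive if multiplicity is counted on average. The contrast restriction cannot simply be dropped (Section 7).

### Method

We start from the MS-GFEM argument of Babuška and Lipton [BL], as used by Alber, Ma and Scheichl [AMS]. It splits a solution locally into a particular part and a harmonic part, and compresses the latter by a Caccioppoli inequality and a weak approximation estimate. We make this splitting at all scales around a node, and look for one small space that serves all scales at once. In the plane we also use the passage to stream functions from [AMS].

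## 2. Reduction to approximation at all scales

Functions in $H_0^1$ are extended by zero, and $A$ is extended by $I$. Cubes are axis-parallel. Unlabelled norms are $L^2$ norms.

Fix an integer $k\ge3/\varepsilon$ and put $\gamma=k+\frac12+\frac d2$. A constant $L\ge8$, depending only on $d,\Lambda,k$, is fixed in Lemma 6. Put $\theta=L^{-\gamma}$. Let $J\ge1$ be the least integer with $L^J\ge H^{-\varepsilon}$. For a node $z$ and $0\le j\le J$ set
$$r_j=2HL^j,\qquad Q_j=z+(-r_j,r_j)^d,\qquad \|v\|_j=\|v\|_{L^2(Q_j)}.$$
Then $r_J\le2LH^{1-\varepsilon}\le 2L$.

Let $X_j$ be the closure in $L^2(Q_j)$ of the restrictions of all $v\in H^1_0(\Omega)$ with $\operatorname{div}(A\nabla v)=0$ in $\Omega\cap Q_j$. Let $\eta$ be Lipschitz and vanish outside $Q_j$. Testing with $\eta^2v$ gives $\|A^{1/2}\nabla(\eta v)\|=\|vA^{1/2}\nabla\eta\|$ for such $v$. By density, every $v\in X_j$ satisfies the Caccioppoli inequality
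$$\eta v\in H_0^1(\Omega),\qquad\|\nabla(\eta v)\|\le\sqrt\Lambda\,\|\nabla\eta\|_\infty\|v\|_j.\tag{1}$$

The restriction $R_j:X_j\to X_{j-1}$ has norm at most one. Divide $Q_{j-1}$ into $m^d$ equal cubes. If $v\in X_j$ has mean zero on each of them, then (1) and Poincaré's inequality give $\|v\|_{j-1}\le Cm^{-1}\|v\|_j$. So $R_j$ is compact, and for each $\tau>0$,
$$R_j\text{ has at most }p(\tau)\text{ singular values}\ge\tau.\tag{2}$$
Here the integer $p(\tau)\ge1$ depends only on $d,\Lambda,\tau$.

For $K\ge1$, call a finite-dimensional subspace $S\subset X_0$ **$K$-admissible** if
$$\inf_{s\in S}\|g-s\|_0\le K\theta^j\|g\|_j\qquad\text{for all }0\le j\le J,\ g\in X_j.\tag{3}$$
Let $\chi_z$ be the multilinear hat function of $\omega_z$.

**Proposition 3.** If $S_z$ is $K$-admissible for every node $z$, then $V=\sum_z\chi_zS_z$ satisfies $\mathcal E(V)\le CKH$.

*Proof.* Let $u=u_f$ and fix $z$. Let $w_j\in H^1_0(\Omega\cap Q_j)$ solve $-\operatorname{div}(A\nabla w_j)=f$ in $\Omega\cap Q_j$. Friedrichs' inequality gives
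$$\|w_j\|+r_j\|\nabla w_j\|\le Cr_j^2\|f\|_j.$$
Put $g_j=w_{j+1}-w_j$ for $j<J$, and $g_J=u-w_J$. Then $g_j\in X_j$ and $u=w_0+\sum_{j=0}^Jg_j$.

Approximate each $g_j$ by (3), and let $s_z\in S_z$ be the sum of the approximants. Apply (1) to $u-w_0-s_z\in X_0$, and use $\|\nabla(\chi_zw_0)\|\le CH\|f\|_0$. This gives
$$\|\nabla(\chi_z(u-s_z))\|\le CK\Big(H\sum_{j=0}^J\theta^jL^{2j}\|f\|_j+H^{-1}\theta^J\|u\|_J\Big).$$

As $z$ varies, the $\omega_z$ have bounded overlap and the $Q_j$ have overlap at most $CL^{jd}$. Also $\sum_z\chi_z=1$ on $\Omega$, and $\theta L^{d/2}\le L^{-k}$. Minkowski's inequality in $\ell^2$ over the nodes yields
$$\Big\|\nabla\Big(u-\sum_z\chi_zs_z\Big)\Big\|\le CK\Big(H\sum_{j\ge0}L^{(2-k)j}\|f\|+H^{-1}L^{-kJ}\|u\|\Big).$$
The claim follows from $k\ge3$, $L^{-kJ}\le H^3$ and $\|u\|\le C\|f\|$. ∎

For Theorem 1 we take $V_z=\chi_zS_z$, where $S_z$ is a $1$-admissible space of least dimension. This choice involves only $A|_{Q_J}$. The next three sections bound that least dimension.

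## 3. The log log bound

Write $s_i(T)$ for the singular values of a compact operator, in decreasing order. Horn's inequality [Ho] states that $\prod_{i\le m}s_i(TT')\le\prod_{i\le m}s_i(T)s_i(T')$. We use it in the way that determinants are used in [LW, HMP], but over geometrically growing cubes.

**Lemma 4.** Let $m=2p(\theta^4)$. For $1\le l\le J$ there is a space $S^l\subset X_0$ of dimension at most $m$ that satisfies (3) with $K=1$ for all $j$ with $l\le j\le\min(2l,J)$.

*Proof.* By (2), $\prod_{i\le m}s_i(R_j)\le\theta^{4m/2}=\theta^{2m}$ for every $j$. Horn's inequality gives
$$s_m(R_1\cdots R_l)^m\le\prod_{i\le m}s_i(R_1\cdots R_l)\le\theta^{2ml}.$$
Let $S^l$ be spanned by the first $m$ left singular vectors of $R_1\cdots R_l$. For $g\in X_j$ with $l\le j\le2l$,
$$\inf_{s\in S^l}\|g-s\|_0\le\theta^{2l}\|g\|_l\le\theta^j\|g\|_j.\qquad∎$$

For an integer $t\ge0$, let $S$ be the sum of the spaces $S^l$ with $l=\lceil J2^{-i}\rceil$, $i=1,\dots,t$. Then $\dim S\le mt$, and (3) holds with $K=1$ for all $j>J2^{-t}$. For the remaining $j$ we use the approximant $0$.

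If $2^t>J$, only $j=0$ remains, so $S$ is $1$-admissible. Since $J\le C\log(1/H)$, this proves **Theorem 1(b)**.

For general $t$, the space $S$ is $K$-admissible with $K=\theta^{-J2^{-t}}\le L^\gamma H^{-\gamma2^{-t}}$. Taking $\varepsilon=1$ and $t=\lfloor n/m\rfloor$ in Proposition 3 proves **Theorem 2(ii)**.

## 4. Bounded dimension on average

Call $j\in\{1,\dots,J-1\}$ *regular* at $z$ if
$$\|v\|_j\le\tfrac14\big(\theta\|v\|_{j+1}+\theta^{-1}\|v\|_{j-1}\big)\qquad\text{for all }v\in X_{j+1}.\tag{4}$$
This is a version of L. Simon's three-annulus property. Let $\nu_z$ be the number of irregular indices. We show that only irregular indices cost dimension, and that most nodes have few of them.

### 4.1 Only irregular indices cost dimension

**Lemma 5.** There is a $1$-admissible space of dimension at most $C(1+\nu_z)$.

*Proof.* Say that $v$ is *slow at $j$* if $\|v\|_{j-1}\ge\theta\|v\|_j$. By (4),
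$$j\text{ regular and }v\in X_{j+1}\text{ slow at }j+1\quad\Longrightarrow\quad\|v\|_{j-1}\ge3\theta\|v\|_j.\tag{5}$$

Let $E_j\subset X_j$ be spanned by the right singular vectors of $R_j$ with singular value at least $\theta$. Every element of $E_j$ is slow at $j$, and no nonzero element of $E_j^\perp$ is.

Suppose that $a,\dots,b-1$ are regular. By (5), a nonzero $e\in E_b$ is slow at each of $a,\dots,b$, and so is nonzero on $Q_a$. Thus restriction to $Q_a$, followed by orthogonal projection, is an injection $E_b\to E_a$. In particular $\dim E_b\le\dim E_a\le p(\theta)$.

Cut $\{1,\dots,J\}$ between $j$ and $j+1$ whenever $j$ is irregular or $\dim E_j\ne\dim E_{j+1}$. By the monotonicity just proved, this produces at most $(1+\nu_z)(1+p(\theta))$ blocks. On a block $\{a,\dots,b\}$ the map $E_b\to E_a$ is bijective.

*Claim.* For $a\le j\le b$ and $g\in X_j$ there is $e\in E_b$ with
$$\|g-e\|_a\le2\theta^{j-a-2}\|g\|_j.\tag{6}$$

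First let $j<b$. Choose $e\in E_b$ so that $w=g-e$, restricted to $Q_a$, is orthogonal to $E_a$. We may assume $\|w\|_a\neq0$. Then $w$ is not slow at $a$. By (5), it is not slow at any of $a,\dots,j$. Therefore
$$\|w\|_a\le\theta^{j-a}\|w\|_j,\qquad\|w\|_{j-1}\le\theta\|w\|_j.$$
Since $e$ is slow at $j+1$, (5) gives
$$3\theta\|e\|_j\le\|e\|_{j-1}\le\|g\|_j+\|w\|_{j-1}\le\|g\|_j+\theta\big(\|g\|_j+\|e\|_j\big).$$
So $\|e\|_j\le\theta^{-1}\|g\|_j$, and hence $\|w\|_a\le2\theta^{j-a-1}\|g\|_j$.

If $j=b>a$, apply this last bound to $g|_{Q_{b-1}}$. If $j=b=a$, take $e=0$. This proves the claim.

Let $Y_a\subset X_a$ be spanned by the right singular vectors of $R_a$ with singular value at least $\theta^3/2$. Let $y$ be the orthogonal projection of $(g-e)|_{Q_a}$ onto $Y_a$. By (6),
$$\|g-e-y\|_{a-1}\le\theta^{\,j-(a-1)}\|g\|_j.$$
The remainder lies in $X_{a-1}$, and $a-1$ is either $0$ or the top index of the next block. Repeating the argument down to index $0$ gives (3) with $K=1$ for
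$$S=\sum_{\text{blocks}}(E_b+Y_a)|_{Q_0}.$$
Each block contributes at most $p(\theta)+p(\theta^3/2)$ dimensions. ∎

### 4.2 A criterion for regularity

**Lemma 6.** One can choose $L=L(d,\Lambda,k)\ge8$ with the following property. If $\bar A$ is constant and symmetric with $I\le\bar A\le\Lambda I$, then every $\bar A$-harmonic $v\in L^2(Q_{j+1})$ satisfies the inequality in (4) with $\frac18$ in place of $\frac14$.

*Proof.* Constants in this proof do not depend on $L$. Let $P$ be the Taylor polynomial of $v$ of degree $k$ at $z$. Interior derivative estimates give
$$\|v-P\|_j\le CL^{-\gamma-1/2}\|v\|_{j+1},\qquad\|v-P\|_{j-1}\le CL^{-2\gamma-1}\|v\|_{j+1}.$$
Equivalence of norms on polynomials gives $\|P\|_j\le CL^{\gamma-1/2}\|P\|_{j-1}$. Together these yield
$$\|v\|_j\le CL^{-1/2}\big(\theta\|v\|_{j+1}+\theta^{-1}\|v\|_{j-1}\big).$$
Take $L$ large. ∎

We use the following standard facts about G-convergence [JKO, Chapter 5].

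- On a bounded open set, every sequence of symmetric coefficients $I\le A_N\le\Lambda I$ has a subsequence that G-converges to some $\bar A$ in the same class.
- G-convergence is local, and solutions of Dirichlet problems with fixed data converge weakly in $H^1$.
- If $v_N\rightharpoonup v$ in $H^1$ on an open subset where $\operatorname{div}(A_N\nabla v_N)=0$, then $A_N\nabla v_N\rightharpoonup\bar A\nabla v$ there.

For a cube $Q$, define a symmetric matrix $\mathbf A(Q)$ by
$$\xi\cdot\mathbf A(Q)\xi=\min_{w\in H^1_0(Q)}\frac1{|Q|}\int_Q(\xi+\nabla w)\cdot A(\xi+\nabla w).$$
This is the subadditive quantity of Dal Maso and Modica, which is central in [AKM]. We have $I\le\mathbf A(Q)\le\Lambda I$. The vector $\mathbf A(Q)\xi$ is the mean flux of the minimizer, so $\mathbf A(Q)$ is continuous under G-convergence.

Let $\operatorname{avg}_i$ denote the average over the $2^{id}$ dyadic subcubes $Q'$ of $Q$ of generation $i$. Gluing minimizers shows that $\mathbf A(Q)\le\operatorname{avg}_i\mathbf A(Q')$. With the Frobenius norm, put
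$$\Delta_i(Q)=\operatorname{avg}_i|\mathbf A(Q')|^2-|\mathbf A(Q)|^2.$$
Then
$$\Delta_i(Q)\ge\operatorname{avg}_i|\mathbf A(Q')-\mathbf A(Q)|^2.\tag{7}$$
Indeed, the difference of the two sides is $2\operatorname{tr}\big[\mathbf A(Q)(\operatorname{avg}_i\mathbf A(Q')-\mathbf A(Q))\big]\ge0$. Applying (7) to the subcubes shows that $\Delta_i(Q)$ is nondecreasing in $i$.

**Lemma 7.** There is an integer $N=N(d,\Lambda,k)$ with the following property. Suppose that $Q_{j+1}\subset\Omega$, and that $Q\supset Q_{j+1}$ is a cube with at most six times its side length. If $\Delta_N(Q)\le1/N$, then $j$ is regular.

*Proof.* We use a compactness argument in the style of Avellaneda and Lin. Suppose the statement fails for every $N$, and rescale $Q$ to the unit cube. We obtain coefficients $A_N$ with $\Delta_N(Q)\le1/N$, and triples of concentric cubes in $Q$ with ratio $L$ and outer side at least $1/6$. We also obtain $A_N$-harmonic functions $v_N$, of norm one on the outer cube, that violate (4).

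Pass to a subsequence along which the triples converge and $A_N$ G-converges to some $\bar A$. By (7) and monotonicity, the matrices $\mathbf A(Q')$ of $\bar A$ are the same for all dyadic $Q'\subset Q$.

Let $Q'$ shrink to a Lebesgue point $x$ of $\bar A$. The minimizer satisfies $\|\nabla w\|_{L^2(Q')}\le\|(\bar A-\bar A(x))\xi\|_{L^2(Q')}$, so $\mathbf A(Q')\to\bar A(x)$. Hence $\bar A$ is constant almost everywhere.

By (1) and Rellich's theorem, a further subsequence of $v_N$ converges weakly in $H^1$ and strongly in $L^2$ on compact subsets of the limiting outer cube. The limit $v$ is $\bar A$-harmonic and has norm at most one on that cube. On the limiting middle and inner cubes,
$$\|v\|_{\rm middle}\ge\tfrac14\big(\theta+\theta^{-1}\|v\|_{\rm inner}\big).$$
This contradicts Lemma 6. ∎

### 4.3 Proof of Theorem 1(a)

Call a cube $Q$ *rough* if $\Delta_N(Q)>1/N$. Fix a cube $P$. Let $\mu_i\in[0,d\Lambda^2]$ be the average of $|\mathbf A(Q)|^2$ over its dyadic subcubes of generation $i$.

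The sum of $\Delta_N(Q)|Q|$ over generation $i$ equals $(\mu_{i+N}-\mu_i)|P|$. Summing over $i$ telescopes and gives the Carleson packing bound
$$\sum_{Q\subset P\text{ dyadic and rough}}|Q|\le M|P|,\qquad M=dN^2\Lambda^2.\tag{8}$$

Next comes a John–Nirenberg argument. Let $\beta_P(x)$ be the number of rough dyadic subcubes of $P$ that contain $x$. Then $\binom{\beta_P(x)}{i}$ counts the strictly nested chains of $i$ such cubes. Applying (8) $i$ times, starting with the innermost cube, gives $\int_P\binom{\beta_P}{i}\le M^i|P|$. By the binomial theorem,
$$\int_P\Big(1+\frac1{2M}\Big)^{\beta_P}\le2|P|.\tag{9}$$

By the one-third trick [HyP], there are $2^d$ dyadic grids such that every cube lies in a cube of one of them with at most six times its side length. Choose such a cube $\widehat Q_j\supset Q_{j+1}$ for each $j$.

These cubes meet $\Omega$ and have side at most $24L$. So they are dyadic subcubes of members of a finite family $\mathcal P$ that is independent of $z$, $H$ and $A$. For fixed $z$ they are distinct, because $L>6$.

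Let $x\in\omega_z$ and let $j$ be irregular. By Lemma 7, either $\widehat Q_j$ is rough or $Q_{j+1}\not\subset\Omega$. In the second case $\operatorname{dist}(x,\partial\Omega)\le2\sqrt d\,r_{j+1}$. Since $r_J\le2L$, we get
$$\nu_z\le C+\log^+\frac1{\operatorname{dist}(x,\partial\Omega)}+\sum_{P\in\mathcal P}\beta_P(x)\qquad(x\in\omega_z).$$

The function $\operatorname{dist}(x,\partial\Omega)^{-1/2}$ is locally integrable, since $\partial\Omega$ is Lipschitz. By (9) and Hölder's inequality, for a small $c>0$ the exponential of $c$ times the right side has integral at most $C$ over $\bigcup_z\omega_z$. Bounded overlap gives $H^d\sum_ze^{c\nu_z}\le C$. Lemma 5 now proves (a). ∎

## 5. Two dimensions

Identify $\mathbb R^2$ with $\mathbb C$. We approximate by generalized polynomials in the sense of Bers.

**Lemma 8.** Let $\tilde A$ be symmetric on $\mathbb C$, with $\Lambda_1^{-1}I\le\tilde A\le\Lambda_1I$ and $\tilde A=I$ outside a bounded set. There is $\alpha=\alpha(\Lambda_1)>0$, and for every integer $q\ge1$ a real function space $Z_q$ of dimension at most $2q$, such that
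$$\inf_{s\in Z_q}\|v-s\|_{L^2(B_{\tau r}(x))}\le C(q,\Lambda_1)\,\tau^{q\alpha}\|v\|_{L^2(B_{2r}(x))}.$$
This holds for every disc $B_{2r}(x)$, every $\tilde A$-harmonic $v$ on it, and every $0<\tau\le1$.

*Proof.* We use the following facts from [AIM, Chapters 3, 5 and 16]. If $v^*$ is a stream function of $\tilde A\nabla v$, then $G=v+iv^*$ solves a real-linear Beltrami equation
$$G_{\bar\zeta}=\mu\,G_\zeta+\mu'\,\overline{G_\zeta},\qquad|\mu|+|\mu'|\le k_0(\Lambda_1)<1.\tag{10}$$
The coefficients $\mu,\mu'$ depend only on $\tilde A$, and vanish where $\tilde A=I$.

Every $H^1_{\rm loc}$ solution of (10) has a Stoilow factorization $F\circ\phi$. Here $F$ is holomorphic and $\phi$ is a quasiconformal homeomorphism of $\mathbb C$ fixing $0$ and $1$. The map $\phi$ depends on the solution, but
$$\phi(B_1)\supset\overline{B_{c_0}},\qquad\phi(B_\tau)\subset B_{C_0\tau^\alpha}\quad(0<\tau\le1),\tag{11}$$
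with $c_0,C_0,\alpha>0$ depending only on $\Lambda_1$.

*The space.* Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms, and let $P$ be a complex polynomial of degree less than $q$. Since $\mathcal S$ is an $L^2$ isometry, the equation
$$h=\mu(P'+\mathcal Sh)+\mu'\,\overline{(P'+\mathcal Sh)}$$
has a unique solution $h\in L^2$. It has compact support. Then $e_P=P+\mathcal Ch$ solves (10) on $\mathbb C$, and $e_P-P\to0$ at infinity. The $e_P$ form a real vector space $E$ of dimension $2q$. Put $Z_q=\operatorname{Re}E$.

In a factorization $e_P=F\circ\phi$, the function $F$ is a polynomial of degree $\deg P$. This is clear for constant $P$. Otherwise $F$ is entire and tends to infinity, so it is a polynomial. Its degree is the winding number of $e_P$ on large circles, which is $\deg P$.

So a nonzero element of $E$ has at most $q-1$ zeros. Therefore evaluation at any $q$ distinct points is a bijection $E\to\mathbb C^q$.

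*Interpolation.* The properties of $E$ just proved survive translations and dilations, so take $x=0$ and $r=1$. We may assume $C_0\tau^\alpha\le c_0/2$, since otherwise $s=0$ suffices.

Normalize $v^*$ to have mean zero on $B_{3/2}$. Both $v$ and $v^*$ solve uniformly elliptic equations. The Caccioppoli and Poincaré inequalities and local boundedness give $\sup_{B_1}|G|\le C\|v\|_{L^2(B_2)}$. Scale so that $|G|\le1$ on $B_1$. It suffices to find $e\in E$ with $|G-e|\le C\tau^{q\alpha}$ on $B_\tau$.

Let $e=F\circ\phi\in E$ agree with $G$ at $q$ distinct points of $B_\tau$. The difference also solves (10), so we can write $e-G=F_1\circ\phi_1$.

*The interpolant is bounded.* Suppose $e\ne0$. Choose $t\in[c_0/2,c_0]$ at distance at least $c_0/(4q)$ from the moduli of all roots of $F$. Comparing linear factors gives
$$\sup_{B_1}|e|\le\sup_{B_{C_0}}|F|\le C\min_{|w|=t}|F(w)|.$$

Suppose this minimum exceeds $1$. Then $(e-G)\circ\phi^{-1}$ has the same winding number on $|w|=t$ as $F$, which is at most $q-1$. But this map equals $F_1\circ(\phi_1\circ\phi^{-1})$ and has at least $q$ zeros inside the circle. Since $\phi_1\circ\phi^{-1}$ is an orientation-preserving homeomorphism, the argument principle gives winding number at least $q$. This is a contradiction. So $|e|\le C$ on $B_1$.

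*The error.* By (11), $F_1$ is bounded by $C$ on $\overline{B_{c_0}}$ and has $q$ distinct zeros $w_i\in B_{C_0\tau^\alpha}$. The maximum principle for $F_1/\prod_i(w-w_i)$ gives $|F_1|\le C\tau^{q\alpha}$ on $B_{C_0\tau^\alpha}$. This disc contains $\phi_1(B_\tau)$. ∎

**Proof of Theorem 1(c).** Fix $x\in\omega_z\cap\Omega$. We claim that there are $c_1=c_1(\Omega,L)>0$ and a coefficient $\tilde A$ as in Lemma 8, with $\Lambda_1=\Lambda_1(\Omega,\Lambda)$, such that the following holds for all $j$. Every $g\in X_j$ agrees on $\Omega\cap B_{2c_1r_j}(x)$ with an $\tilde A$-harmonic function on $B_{2c_1r_j}(x)$ of norm at most $C\|g\|_j$.

To see this, recall that $r_j\le2L$ and $B_{r_j/2}(x)\subset Q_j$. There is a radius, depending only on $\Omega$, for which the disc about $x$ has one of two forms.

- It lies in $\Omega$. Then take $\tilde A=A$.
- In rotated coordinates, it meets $\Omega$ in the region above a Lipschitz graph $y_2=\Gamma(y_1)$. Then use the bi-Lipschitz reflection $\varrho(y)=(y_1,2\Gamma(y_1)-y_2)$. Extend $g$ oddly, push $A$ forward by $\varrho$, and set $\tilde A=I$ outside $B_{4c_1L}(x)$. Points $y$ below the graph satisfy $|\varrho(y)-x|\le C|y-x|$, so the claim holds for small $c_1$.

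Choose $q$ with $q\alpha\ge\gamma+1$. Since $Q_0\subset B_{3r_0}(x)$, we apply Lemma 8 with $r=c_1r_j$ and $\tau=3L^{-j}/c_1$. There is a constant $j_0$ such that for $j\ge j_0$ we have $\tau\le1$ and an error of at most $\theta^j\|g\|_j$.

Multiply $Z_q$ by $1_\Omega$, restrict to $Q_0$, and project orthogonally onto $X_0$. This does not increase the error. Finally, add the left singular vectors of $R_1$ with singular value at least $\theta^{j_0}$, which take care of $1\le j<j_0$. The resulting space is $1$-admissible and has dimension at most $2q+p(\theta^{j_0})$. ∎

## 6. The lower bound

We construct many solutions that are orthogonal near a point, each growing slowly over its own range of scales. Changing the slow mode from one range to the next recalls the Pliś–Miller counterexamples to unique continuation. Here a shear of the torus relabels all modes at once. The quotient sphere we use is the one that underlies the Zorich map.

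**Lemma 9.** There are absolute constants $\Lambda_0,c>0$ with the following property. Let $\rho>0$, let $m_1\ge1$ be an integer, and put $R=\rho\exp(2^{m_1}+1)$. Then there is a scalar coefficient $1\le\kappa\le\Lambda_0$ on $B_{3R}\subset\mathbb R^3$ such that, for every integer $1\le m_0\le m_1$, there is a space $W$ of compactly supported $H^1(B_{3R})$ functions with $\dim W=m_1-m_0+1$ and
$$\|\nabla u\|_{L^2(B_\rho)}\ge c\,\rho\,\exp(2^{m_0}/4)\,\|\operatorname{div}(\kappa\nabla u)\|_{L^2(B_{3R})}\qquad(u\in W).\tag{12}$$

*Proof.* By scaling, take $\rho=1$.

*Step 1: geometry.* Let $\Sigma$ be the quotient of the flat torus $(\mathbb R/2\pi\mathbb Z)^2$ by $(x,y)\sim(-x,-y)$. It consists of two squares glued along their boundaries. So it is a piecewise linear (PL) sphere, and there is a bi-Lipschitz homeomorphism $\iota:\Sigma\to S^2$.

The shear $\sigma(x,y)=(x+y,y)$ induces a PL homeomorphism of $\Sigma$ that preserves area and orientation. Every orientation-preserving PL homeomorphism of a sphere is PL isotopic to the identity [Gu]. Hence there is a PL, and therefore bi-Lipschitz, homeomorphism $(t,p)\mapsto(t,h_t(p))$ of $[0,1]\times\Sigma$ with $h_0=\mathrm{id}$ and $h_1=\sigma$.

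Put $i(s)=0$ for $s<2$ and $i(s)=\lfloor\log_2s\rfloor$ for $s\ge2$. Put $t(s)=\max\{0,\,s+1-2^{i(s)+1}\}$. Define
$$\Phi:\mathbb R\times\Sigma\to\mathbb R^3\setminus\{0\},\qquad\Phi(s,p)=e^s\,\iota\big(h_{t(s)}(\sigma^{i(s)}p)\big).$$
Since $h_1=\sigma$, the pieces match at $s=2,4,8,\dots$. So $\Phi$ is a locally bi-Lipschitz homeomorphism, and $|\Phi(s,p)|=e^s$.

*Step 2: a matrix coefficient.* Let $\delta=1/40$. Define a symmetric $A$ on $\mathbb R^3$ by pushing forward under $\Phi$ the energy density
$$e^s\Big(|\partial_sU|^2+\delta\big(|\partial_xU|^2+|\partial_yU-i(s)\partial_xU|^2\big)\Big)\,ds\,dp.\tag{13}$$

On a slab where $i(s)=i$, use the coordinate $p'=\sigma^ip$. Then (13) becomes
$$e^s\big(|\partial_sU|^2+\delta|\nabla_{p'}U|^2\big)\,ds\,dp',$$
and $\Phi$ becomes $e^s\iota(h_{t(s)}(p'))$. The singular values of the differential of this map are comparable to $e^s$, uniformly in $i$. So its Jacobian is comparable to $e^{3s}$, and $A$ is uniformly elliptic with absolute constants.

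*Step 3: separated solutions.* The functions $\cos(x+my)$, $m\ge1$, are well defined on $\Sigma$. They are orthogonal and have equal norms. Lifting to the torus shows that $b_m(s)\cos(x+my)$ solves the Euler–Lagrange equation of (13) when
$$b_m''+b_m'=\lambda_m(s)b_m,\qquad\lambda_m(s)=\delta\big(1+(m-i(s))^2\big).$$

Take the $C^1$ solution that equals $e^{\alpha_ms}$ for $s\le0$, where $\alpha_m>0$ and $\alpha_m^2+\alpha_m=\delta(1+m^2)$. Since $(e^sb_m')'=\lambda_me^sb_m$, both $b_m$ and $b_m'$ stay positive. The quotient $q_m=b_m'/b_m$ satisfies
$$(q_m+\log b_m)'=\lambda_m-q_m^2\le\lambda_m.$$
We have $\sum_{l\ge1}2^{-l}(1+l^2)=7$ and $1+m^2\le\frac54\,2^m$. So for $0\le s\le2^m+1$,
$$q_m+\log b_m\le\delta\Big(2(1+m^2)+\sum_{i=0}^{m-1}2^i\big(1+(m-i)^2\big)+1\Big)\le10\,\delta\,2^m.$$
On this interval it follows that
$$b_m+b_m'\le b_me^{q_m}\le\exp(2^m/4).\tag{14}$$

*Step 4: cutting off.* Fix a smooth $\eta$ with $\eta=1$ on $(-\infty,0]$ and $\eta=0$ on $[1,\infty)$. For $1\le m\le m_1$ define $u_m$ by
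$$u_m\circ\Phi=\eta(s-2^m)\,b_m(s)\cos(x+my).$$
This function is bounded, has finite energy, and is supported in $\overline{B_R}$. So $u_m\in H^1(\mathbb R^3)$.

Integrate by parts in (13). There is no contribution from $s=-\infty$, because $e^sb_m'\to0$ there. We find that $f_m=-\operatorname{div}(A\nabla u_m)$ is the function given by
$$f_m\circ\Phi=-\frac{e^s}{|\det D\Phi|}\big(\eta''b_m+2\eta'b_m'+\eta'b_m\big)\cos(x+my),$$
with $\eta$ evaluated at $s-2^m$. The $f_m$ are supported in the disjoint shells $2^m\le s\le2^m+1$. By (14),
$$\|f_m\|^2\le C\exp(-2^m)\exp(2^m/2)=C\exp(-2^m/2).$$

The ball $B_1$ corresponds to $s<0$. There the $u_m$ are orthogonal in energy. The energy of $u_m$ in $B_1$ is a fixed multiple of
$$\int_{-\infty}^0e^s\big(b_m'^2+\lambda_mb_m^2\big)\,ds=\alpha_m\ge\alpha_1.$$
So (12), with $A$ in place of $\kappa$, holds on $W^0=\operatorname{span}\{u_{m_0},\dots,u_{m_1}\}$.

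*Step 5: a scalar coefficient.* By Marino and Spagnolo [MS], every symmetric uniformly elliptic coefficient is a G-limit of scalar coefficients. Their positive upper and lower bounds depend only on the dimension and the original bounds.

Let $\kappa_N$ be such a sequence for $A|_{B_R}$. Outside $B_R$ set $\kappa_N=1$ and redefine $A=I$. This does not change the $f_m$. By locality, $\kappa_NI$ G-converges to $A$ on $B_{3R}$.

For $u\in W^0$ put $f=-\operatorname{div}(A\nabla u)$. Let $u^N\in H_0^1(B_{3R})$ solve $-\operatorname{div}(\kappa_N\nabla u^N)=f$. Then $u^N\rightharpoonup u$ in $H^1$. In the shell $B_{3R}\setminus\overline{B_R}$ the $u^N$ are harmonic, so there they tend to zero in $C^1_{\rm loc}$.

Fix $\chi\in C_c^\infty(B_{3R})$ with $\chi=1$ on $B_{2R}$. Then
$$-\operatorname{div}\big(\kappa_N\nabla(\chi u^N)\big)\to f\ \text{ in }L^2,\qquad\int_{B_1}\nabla(\chi u^N)\cdot\nabla u\to\|\nabla u\|^2_{L^2(B_1)}.$$
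Both limits are uniform on the unit sphere of the finite-dimensional space $W^0$.

So for large $N$ the space $W=\{\chi u^N:u\in W^0\}$ has the same dimension as $W^0$ and satisfies (12) with half the constant. One $N$ works for all of the finitely many values of $m_0$. Finally, multiply $\kappa_N$ by an absolute constant so that it is at least $1$. ∎

**Proof of Theorem 2(i).** Choose a ball $B\subset\mathbb R^3$ and cubes $T\Subset T^*\subset\mathbb R^{d-3}$ with $B\times T^*\Subset\Omega$. Choose $\psi\in C_c^\infty(T^*)$ with $\psi=1$ on $T$. If $d=3$, read all cubes in $\mathbb R^{d-3}$ as a single point of measure one, and take $\psi=1$.

For all integers $l\ge l_0$, with $l_0$ large, place disjoint balls of radius $9e^{-l/2}$ in $B$. This is possible because the radii are summable. At the centre of the $l$-th ball put the coefficient of Lemma 9 with
$$\rho=e^{-l},\qquad m_1=\lfloor\log_2(l/2)\rfloor.$$
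It fits, since $3R\le3e\cdot e^{-l/2}$. Set $\kappa=1$ elsewhere, and extend $\kappa$ to be constant in the last $d-3$ variables. This coefficient does not depend on $H$ or $n$.

Given $H\le H_0$ and $n$, take $l=\lceil\log(1/H)\rceil$. Then $H/e<\rho\le H$ and $2^{m_1}>l/4\ge4^n$. So $m_0=m_1-2n+1$ is at least $1$, and $2^{m_0}/4\ge4^{-n}l/8$.

The corresponding space $W$ has dimension $2n$. Choose a basis $w_1,\dots,w_{2n}$ whose gradients are orthonormal in $L^2(B_\rho)$. The product $\psi w_i\in H_0^1(\Omega)$ solves the equation with right-hand side
$$F_i=-\psi\operatorname{div}(\kappa\nabla w_i)-\kappa w_i\Delta\psi.$$
Friedrichs' inequality in $B$ gives $\|w_i\|\le C\|\operatorname{div}(\kappa\nabla w_i)\|$. So (12) yields
$$\|F_i\|\le CH^{-1+4^{-n}/8}.\tag{15}$$

Choose disjoint cubes $T'\subset T$ of side $2H$ that cover at least half of $T$. On each $B_\rho\times T'$ the $2n$ fields $\nabla(\psi w_i)$ are orthogonal, each with squared norm $|T'|$. The gradients of $V$ restrict there to a space of dimension at most $n$. By Bessel's inequality, the squared distances of the $2n$ fields from that space sum to at least $n|T'|$.

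Summing over $T'$ gives
$$\sum_{i=1}^{2n}\ \inf_{v\in V}\|\nabla(\psi w_i-v)\|^2\ge n|T|/2.$$
So some term is at least $|T|/4$. With (15), this gives $\mathcal E(V)\ge cH^{1-4^{-n}/8}$. ∎

## 7. Scope

**Theorem 2(i) needs a lower bound on the contrast.** Let $\Omega=(0,1)^d$ and $1/H\in\mathbb N$, and fix $L$ as for $\Lambda=2$. Odd reflection extends each $g\in X_j$ to a solution of the reflected equation on all of $Q_j$, with norm at most $C\|g\|_j$.

If $\Lambda$ is close enough to $1$, all solutions on full cubes satisfy (4). This follows from the compactness argument of Lemma 7 with $\Lambda\to1$, where the G-limit is $I$.

Lemma 5 uses only (2) and (4), so it applies to these solution spaces with no irregular index. Multiplying by $1_\Omega$ and projecting onto $X_0$ gives a $C$-admissible space of bounded dimension. By Proposition 3, bounded multiplicity then suffices in every dimension.

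**What is not proved.** We do not determine the threshold contrast. The theorems concern approximation and sparsity, and give no bound on the cost of computing the basis or on its condition number. The constants in Theorem 1(a) come from a compactness argument and are not explicit in $\Lambda$.
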